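\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\acz}{\mathsf{AC}^0}
\newcommand{\SYM}{\mathsf{SYM}}
\newcommand{\THR}{\mathsf{THR}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\pmo}{\{\pm1\}}

\title{Exchanging size and error:\\ Correlation bounds and pseudorandom generators\\ for thresholds of constant-depth circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider constant-depth circuits with a threshold gate at the top. Servedio and Tan showed how to $\eps$-fool size-$S$ circuits of this kind with seed length $2^{O(\sqrt{\log S})}+\polylog(1/\eps)$. The first term goes back to Luby, Veli\v{c}kovi\'c and Wigderson.

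We exchange the roles of size and error. If the top gate has integer weights at most $W$, and in particular if it is a majority gate, we obtain seed length
\[
\polylog(SW)+2^{O(\sqrt{\log(1/\eps)})}.
\]
This is an exponential improvement in the dependence on $S$. Replacing the $O(\cdot)$ by $o(\cdot)$ would improve the Luby--Veli\v{c}kovi\'c--Wigderson bound for arbitrary symmetric top gates. For unrestricted weights we obtain the weaker bound $\poly(\log S,1/\eps)$.

The main step is a correlation bound of $n^{-\Omega(\log n)}$ against such circuits of size and weight $2^{n^{\Omega(1)}}$. Its proof uses a rank argument to gain a factor $n^{\Omega(1)}$ in each of $\Omega(\log n)$ applications of Cauchy--Schwarz.
\end{abstract}

\section{Introduction}

A $\SYM$ gate computes a symmetric function of its inputs, and a $\THR$ gate computes a linear threshold function. Adding one such gate on top of an $\acz$ circuit makes pseudorandom generators (PRGs) much harder to construct. Luby, Veli\v{c}kovi\'c and Wigderson~\cite{LVW} fooled size-$S$ $\SYM\circ\AND$ circuits with seed length $2^{O(\sqrt{\log(S/\eps)})}$. Servedio and Tan improved the dependence on the error.

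\begin{theorem}[\cite{ST}]\label{thm:ST}
Size-$S$ $\SYM\circ\acz$ and $\THR\circ\acz$ circuits can be $\eps$-fooled with seed length $2^{O(\sqrt{\log S})}+\polylog(1/\eps)$.
\end{theorem}

We improve the dependence on $S$ for threshold gates. Write $\THR_W$ for a threshold gate whose weights are integers of absolute value at most $W$, and $\MAJ$ for $\THR_1$.

\begin{theorem}[Main result]\label{thm:main}
Let $d$ be a constant.
\begin{enumerate}
\item[(a)] There is a PRG that $\eps$-fools size-$S$ $\THR_W\circ\acz_d$ circuits with seed length
\[
(\log SW)^{O(d)}+2^{O(\sqrt{\log(1/\eps)})}.
\]
\item[(b)] There is a PRG that $\eps$-fools size-$S$ $\THR\circ\acz_d$ circuits, with arbitrary weights, with seed length $(\log S)^{O(d)}\eps^{-O(1)}$.
\end{enumerate}
\end{theorem}

Part (a) is our main contribution, and part (b) is a by-product of one of its steps. For $W\le 2^{\polylog S}$, the seed length in (a) is $\polylog(S)$ for every $\eps\ge 2^{-(\log\log S)^2}$, and it is $2^{o(\sqrt{\log S})}$ whenever $\eps\ge S^{-o(1)}$. Part (a) also applies to symmetric gates that do not oscillate much.

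\begin{corollary}\label{cor:sym}
Consider size-$S$ $\SYM\circ\acz_d$ circuits whose top gate changes value at most $V$ times as the Hamming weight of its input increases. They can be $\eps$-fooled with seed length $(\log S)^{O(d)}+2^{O(\sqrt{\log(V/\eps)})}$.
\end{corollary}

\paragraph{Both parameters at once.}
Using the better of Theorems~\ref{thm:ST} and~\ref{thm:main}(a) gives, for $\MAJ\circ\acz$, seed length
\[
2^{O(\sqrt{\log\min\{S,1/\eps\}})}+\polylog(S/\eps).
\]
Section~\ref{sec:barriers} explains why the first term is hard to improve.

\subsection{Prior PRGs and correlation bounds}

Viola~\cite{Vio} extended the bound of~\cite{LVW} to $\SYM\circ\acz$ through the Nisan--Wigderson framework~\cite{NW}. Lovett and Srinivasan~\cite{LS}, Servedio and Tan~\cite{ST} and Kumar~\cite{Kum} proved exponentially small correlation bounds. These hold only up to size $n^{O(\log n)}$, which is the source of the term $2^{O(\sqrt{\log S})}$. Chattopadhyay et al.~\cite{CHL} recently obtained polylogarithmic seed length for $\acz[q]$, where $q$ is a fixed prime power. This settles the case of a parity gate at the top, but does not cover majority. See Table~\ref{tab}.

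For exponential-size $\MAJ\circ\acz$ circuits, the method of Aspnes et al.~\cite{ABFR} gives a correlation bound of $n^{-\Omega(1)}$. The generator of Meka and Zuckerman~\cite{MZ} for polynomial threshold functions (PTFs) on the cube has seed length exponential in the degree. In Gaussian space, seed length polynomial in the degree and in $1/\eps$ is known~\cite{OST,KM,DK}.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & Top gate & Size & Correlation & Seed length\\ \hline
\cite{Vio} & $\SYM,\THR$ & $n^{c\log n}$ & $n^{-c\log n}$ & $2^{O(\sqrt{\log(S/\eps)})}$\\ \hline
\cite{ST} & $\SYM,\THR$ & $n^{c\log n}$ & $\exp(-\Omega(n^{0.499}))$ & $2^{O(\sqrt{\log S})}+\log^{4.01}(1/\eps)$\\ \hline
\cite{Kum} & $\SYM,\THR$ & $n^{c\log n}$ & $\exp(-\Omega(n^{0.999}))$ & $2^{O(\sqrt{\log S})}+\log^{2.01}(1/\eps)$\\ \hline
\cite{CHL} & parity & $2^{n^c}$ & $2^{-n^c}$ & $\polylog(S/\eps)$\\ \hline\hline
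This paper & $\THR_W$ & $S,W\le2^{n^c}$ & $n^{-c\log n}$ & $\polylog(SW)+2^{O(\sqrt{\log(1/\eps)})}$\\ \hline
\end{tabular}
\caption{Bounds for one gate on top of $\acz_d$. The constant $c>0$ may depend on $d$.}\label{tab}
\end{table}

\subsection{The main technical contribution: a correlation bound for exponential size}

\begin{theorem}\label{thm:corr}
There are a constant $c>0$ and a polynomial-time computable function $H:\{0,1\}^n\to\{0,1\}$ with the following property. For every constant $d$ and all large $n$, every size-$S$ $\THR_W\circ\acz_d$ circuit with $S,W\le 2^{n^{c/d}}$ agrees with $H$ on at most a $\frac12+n^{-c\log n}$ fraction of the inputs.
\end{theorem}

As in~\cite{Vio,LS,ST}, $H$ is the function of Razborov and Wigderson~\cite{RW}, here with different parameters. The bound is tight for this function, as we note in Section~\ref{sec:barriers}.

\paragraph{Circuits with several majority gates.}
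A theorem of Beigel extends the generator to majority gates placed anywhere in the circuit.

\begin{corollary}\label{cor:many}
Constant-depth circuits of size $S$ that contain $s$ majority gates can be $\eps$-fooled with seed length $\poly(s,\log S)+2^{O(\sqrt{\log(1/\eps)})}$.
\end{corollary}

\subsection{Barriers, and what remains open}\label{sec:barriers}

A symmetric gate with $V$ changes of value is a constant plus a signed sum of $V$ $\MAJ$ gates on the same inputs. So error $\eps/V$ against $\MAJ$ gives error $\eps$ against that gate, which proves Corollary~\ref{cor:sym}. Taking $V=S$ recovers the bounds of~\cite{LVW,Vio}.

The same reduction shows that seed length $\polylog(S)+2^{o(\sqrt{\log(1/\eps)})}$ for $\MAJ\circ\AND$ would give seed length $2^{o(\sqrt{\log S})}$ for all of $\SYM\circ\AND$ at constant error. No such generator is known, and \cite[Section 1.3]{ST} describes the consequences that strong improvements would have for $\mathsf{ACC}^0$. Similarly, $H$ is a parity of $n^{O(\log n)}$ conjunctions, so it has correlation $n^{-O(\log n)}$ with some $\MAJ\circ\AND$ circuit of size $n^{O(\log n)}$.

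We do not improve Theorem~\ref{thm:ST} for arbitrary symmetric gates. We also do not prove the natural strengthening of Theorem~\ref{thm:main}(a) in which the dependence on $W$ disappears. The weight bound is used in Section~\ref{sec:corr}, to limit the range of an integral and the size of certain interpolating polynomials.

\subsection{The structure of the argument}

Probabilistic polynomials turn the circuit into $\sgn(p)$ for a low-degree polynomial $p$. The sign function is an integral of functions $1/(p-\zeta)$ with $\zeta\notin\mathbb R$, so it suffices to bound the mean of $h/(p-\zeta)$, where $h$ is the hard function. We use a sequence of box norms $\|\cdot\|_0\le\dots\le\|\cdot\|_K$ with $K=\Theta(\log n)$. The first is the absolute value of the mean, and the last is at most the maximum modulus. There are two ingredients.
\begin{enumerate}
\item[(1)] \textbf{A doubling inequality.} If the $l_a$ have low degree and the $g_a$ are arbitrary, then $\|\sum_a g_al_a\|_k^2\le2\sum_{a,a'}\|g_al_{a'}\|_{k+1}^2$.
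\item[(2)] \textbf{The target is uniform.} The product of $h$ with any low-degree polynomial of moderate size has exponentially small norm.
\end{enumerate}
We write $1/(p-\zeta)$, up to a tiny error, as an average over $B=n^{\Omega(1)}$ nearby poles $\zeta_a$. We take $g_a=h/(p-\zeta_a)$ and let $l_a$ be the corresponding Lagrange polynomial in $p$. By (2), the terms with $a\ne a'$ in (1) are negligible. Each of the $K$ steps therefore gains a factor of about $\sqrt B$.

A correlation bound of $n^{-\Omega(\log n)}$ is too weak for a hybrid argument over $S$ output bits. Section~\ref{sec:reduce} first reduces the number of random bits to $\poly(\log S,1/\eps)$, and Appendix~\ref{sec:NW} applies the Nisan--Wigderson generator to those bits.

\subsection{Relation to earlier techniques}

The proofs in~\cite{Vio,LS,ST,Kum} use a switching lemma to reach bottom fan-in $O(\log n)$, and then apply the multiparty bound of Babai, Nisan and Szegedy~\cite{BNS}. We keep the latter calculation, as ingredient (2), but never reduce the degree. Ingredient (1) rests on the observation behind~\cite{Smo,ABFR,CHL}: multiplying by a low-degree polynomial barely enlarges the space of polynomials of degree about $n/2$. Approximating the sign by rational functions is due to Newman~\cite{New}.

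Section~\ref{sec:reduce} uses the iterated restrictions of Ajtai and Wigderson~\cite{AW}. It adapts to the cube the Gaussian method of mollifying a PTF by its derivatives~\cite{Kan,OST,KM}. Lemma~\ref{lem:noise} is a simple relative of the recent Gotsman--Linial theorem~\cite{OAI}, and borrows its idea of counting edges through a Hilbert--Schmidt norm.

\section{Preliminaries}

Logarithms are binary, and $C$ is an absolute constant that may change from line to line. We identify $\{0,1\}$ with $\pmo$, write $\chi_S$ for the Fourier characters, and write $x^i$ for $x$ with coordinate $i$ flipped. The symbol $|\cdot|$ also denotes the Euclidean and Frobenius norms. The size of a circuit bounds both its number of inputs and its fan-ins. Our generators run in time polynomial in the number of outputs, $\log(SW)$ and $1/\eps$.

The \emph{weight} of an integer polynomial $q$ in $0/1$ variables is the sum of the absolute values of its coefficients. A \emph{$(D,w)$-PTF} is a function $\mathbf 1[q(x)\ge1]$ where $q$ has degree at most $D$ and weight at most $2^w$. In $\pm1$ notation it is $\sgn(p)$ for $p=2q-1$, and $1\le|p|\le2^{w+2}$. A $\THR_W$ gate of fan-in at most $S$ is a $(1,O(\log SW))$-PTF.

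\begin{fact}[\cite{BRS,Tar}]\label{fact:prob}
Let the inputs of a $(D,w)$-PTF be computed by depth-$d$ circuits of total size $s$, and let $0<\eta<1/2$. There is a random $(D\Lambda,w+D\Lambda)$-PTF, with $\Lambda=(\log(s/\eta))^{O(d)}$, that agrees with the composition on each fixed input with probability at least $1-\eta$.
\end{fact}

The construction replaces each OR gate by $1-\prod_j(1-\sum_{i\in T_j}x_i)$ for $O(\log s\log(s/\eta))$ random sets $T_j$, and treats AND gates dually. Composing gives integer polynomials of degree at most $\Lambda$ and weight at most $2^\Lambda$. A generator that $\eps$-fools the resulting PTFs also $(\eps+2\eta)$-fools the composition.

\begin{fact}[\cite{Bra}]\label{fact:bra}
Constant-depth circuits of size $s$ are $\eta$-fooled by $(\log(s/\eta))^{O(1)}$-wise independent uniform bits.
\end{fact}

\begin{fact}[Hypercontractivity, see~\cite{OD}]\label{fact:hyp}
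If $Q$ maps the cube to a Euclidean space and $a\ge2$, then $(\E|Q|^a)^{2/a}\le\sum_S(a-1)^{|S|}|\widehat Q(S)|^2$.
\end{fact}

The vector-valued form follows from the scalar one by Minkowski's inequality.

\subsection{Box norms}

Split the variables into $K\ge2$ blocks of size $N$. Let $\nu$ be a distribution on $\pmo^N$ such that $\widehat\nu(S):=\E_{e\sim\nu}\chi_S(e)\ge0$ for all $S$. Fix $0\le k\le K$, let $x$ be uniform, and draw $e_1,\dots,e_k$ independently from $\nu$. For $\omega\in\{0,1\}^k$, obtain $x^\omega$ from $x$ by multiplying block $j$ coordinatewise by $e_j$ whenever $\omega_j=1$. With $\mathcal C$ denoting complex conjugation, put
\[
\langle(u_\omega)\rangle_k=\E\prod_{\omega}\mathcal C^{|\omega|}u_\omega(x^\omega),\qquad
\|u\|_k=|\langle(u,\dots,u)\rangle_k|^{1/2^k}.
\]
In particular $\|u\|_0=|\E u|$.

\begin{fact}\label{fact:gcs}
We have $|\langle(u_\omega)\rangle_k|\le\prod_\omega\|u_\omega\|_k$. Each $\|\cdot\|_k$ is a seminorm, and $\|u\|_0\le\dots\le\|u\|_K\le\max|u|$. Also $\|u\chi_S\|_K=\|u\|_K$ for every $S$.
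\end{fact}

\begin{proof}
This is the argument of Gowers~\cite{Gow}. Condition on everything except $e_j$ and block $j$ of $x$. The expectation then has the form $\sum_S\widehat\nu(S)\widehat F(S)\overline{\widehat G(S)}$, where $F$ collects the factors with $\omega_j=0$ and $G$ the others. This form is positive semidefinite, so applying Cauchy--Schwarz once for each $j$ proves the first claim. Expanding a sum gives the triangle inequality. Taking $u_\omega=1$ on half of the cube gives monotonicity. Finally, $\prod_\omega\chi_S(x^\omega)=1$ because $K\ge2$.
\end{proof}

\section{Ingredient (1): A doubling inequality}\label{sec:double}

In Sections~\ref{sec:double}--\ref{sec:corr}, $K$ is a sufficiently large integer and
\[
B=2^K,\qquad b=B^6,\qquad \ell=B^{13},\qquad N=b\ell,\qquad \beta=\frac1{1000B^3},\qquad J=\lfloor(\tfrac12-\beta)N\rfloor .
\]
Let $\cF=\{F\subseteq[N]:J-10B^3<|F|\le J\}$ and define
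\[
\nu(e)=\frac{\big(\sum_{F\in\cF}\chi_F(e)\big)^2}{2^N|\cF|},\qquad\text{so that}\qquad
\widehat\nu(S)=\Pr_{F\in\cF}[F\triangle S\in\cF]\ge0 .
\]
Let $\cF^+=\{F:J-11B^3<|F|\le J+B^3\}$. The $12B^3$ sizes that occur in $\cF^+$ lie in $[(\frac12-2\beta)N,N/2)$. In this range, consecutive binomial coefficients have ratio between $1$ and $1+10\beta$. Hence
\begin{equation}\label{eq:folner}
|\cF^+|\le1.2\,e^{0.12}|\cF|\le2|\cF| .
\end{equation}

\begin{lemma}\label{lem:double}
Let $0\le k<K$. Let $g_1,\dots,g_m$ be arbitrary complex functions, and let $l_1,\dots,l_m$ be complex polynomials of degree at most $B^2$. Then
\[
\Big\|\sum_ag_al_a\Big\|_k^2\le2\sum_{a,a'}\|g_al_{a'}\|_{k+1}^2 .
\]
\end{lemma}

\begin{proof}
Let $u=\sum_ag_al_a$. Fix $e_1,\dots,e_k$ and all of $x$ except block $k+1$, which we call $y$. For $\alpha:\{0,1\}^k\to[m]$ define
\[
G_\alpha(y)=\prod_\omega\mathcal C^{|\omega|}g_{\alpha(\omega)}(x^\omega),\qquad
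L_\alpha(y)=\prod_\omega\mathcal C^{|\omega|}l_{\alpha(\omega)}(x^\omega).
\]
Then $\prod_\omega\mathcal C^{|\omega|}u(x^\omega)=\sum_\alpha G_\alpha L_\alpha$, and each $L_\alpha$ has degree at most $2^kB^2\le B^3$.

Consider the square matrix with entries
\[
M_{(\alpha,F),(\alpha',F')}=\E_y[G_\alpha\chi_F\cdot L_{\alpha'}\chi_{F'}],\qquad F,F'\in\cF .
\]
All the functions $L_{\alpha'}\chi_{F'}$ lie in the span of the characters indexed by $\cF^+$. By~\eqref{eq:folner}, $M$ has rank at most $2|\cF|$. Moreover
\[
\operatorname{tr}M=|\cF|\sum_\alpha\E_y[G_\alpha L_\alpha],\qquad
|M|^2=|\cF|\sum_{\alpha,\alpha'}\sum_S\widehat\nu(S)\,\big|\widehat{G_\alpha L_{\alpha'}}(S)\big|^2 .
\]
Every square matrix satisfies $|\operatorname{tr}M|^2\le\operatorname{rank}(M)\,|M|^2$. Therefore
\[
\Big|\E_y\sum_\alpha G_\alpha L_\alpha\Big|^2\le2\sum_{\alpha,\alpha'}\E_{y,\,e\sim\nu}\Big[(G_\alpha L_{\alpha'})(y)\,\overline{(G_\alpha L_{\alpha'})(ye)}\Big].
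\]
Now average over the fixed data. By Jensen's inequality the left side is at least $\|u\|_k^{2^{k+1}}$. The term $(\alpha,\alpha')$ on the right becomes a form $\langle\cdot\rangle_{k+1}$ in which $g_{\alpha(\omega)}l_{\alpha'(\omega)}$ sits at both $(\omega,0)$ and $(\omega,1)$. Fact~\ref{fact:gcs} gives
\[
\|u\|_k^{2^{k+1}}\le2\sum_{\alpha,\alpha'}\prod_\omega\|g_{\alpha(\omega)}l_{\alpha'(\omega)}\|_{k+1}^2
=2\Big(\sum_{a,a'}\|g_al_{a'}\|_{k+1}^2\Big)^{2^k}.\qedhere
\]
\end{proof}

\section{Ingredient (2): The target is uniform}

Split block $j$ into $b$ groups of $\ell$ variables, and let $z_{j,i}\in\mathbb F_2$ be the parity of its $i$th group. The hard function, on $KN\le B^{20}$ variables, is
\[
h=(-1)^{\sum_{i=1}^b\prod_{j=1}^Kz_{j,i}} .
\]

\begin{lemma}\label{lem:target}
If $q$ is a complex polynomial of degree at most $B^2$ with $\max|q|\le2^{B^3}$, then $\|hq\|_k\le2^{-B}$ for all $k\le K$.
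\end{lemma}

\begin{proof}
We first bound $\widehat\nu(S)$ for $|S|\ge\ell$. If $F$ and $F\triangle S$ both lie in $\cF$, then
\[
|F\cap S|\ge|S|/2-5B^3\ge(\tfrac12-\tfrac\beta2)|S| .
\]
Conditioned on $|F|$, the left side is hypergeometric with mean at most $(\frac12-\beta)|S|$. Hoeffding's inequality gives $\widehat\nu(S)\le e^{-\beta^2\ell/2}$. It follows that the $b$ group parities of $e\sim\nu$ are within $\ell_1$ distance $2^be^{-\beta^2\ell/2}$ of uniform.

The exponent of $h$ is linear in each block, so $\prod_{\omega\in\{0,1\}^K}h(x^\omega)=h(e_1,\dots,e_K)$. With uniform parities this has mean $(1-2/B)^b$. Hence
\[
\|h\|_K^B\le e^{-2B^5}+K2^{B^6}e^{-B^7/(2\cdot10^6)}\le2^{-B^5},
\]
so $\|h\|_K\le2^{-B^4}$. The polynomial $q$ has at most $(KN+1)^{B^2}$ nonzero Fourier coefficients, each of modulus at most $2^{B^3}$. By Fact~\ref{fact:gcs},
\[
\|hq\|_k\le(KN+1)^{B^2}2^{B^3}2^{-B^4}\le2^{-B}.\qedhere
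\]
\end{proof}

\section{Bounding the correlation}\label{sec:corr}

\begin{lemma}\label{lem:res}
If $p$ is a real polynomial of degree at most $B$ with $\max|p|\le2^{2B}$, then
\[
\Big|\E\frac{h}{p-\mathrm i}\Big|\le2(2/B)^{K/2}+8\cdot2^{-B}.
\]
\end{lemma}

\begin{proof}
Put $\rho=1/(4K)$ and $r_\zeta=1/(p-\zeta)$. For $0\le k\le K$ let
\[
\mathcal N_k=\sup_{|\zeta-\mathrm i|\le k\rho}\|hr_\zeta\|_k .
\]
All these $\zeta$ have imaginary part at least $3/4$, so $\mathcal N_K\le4/3$. We want to bound $\mathcal N_0$.

Fix $k<K$ and $\zeta$ with $|\zeta-\mathrm i|\le k\rho$. Let $\xi=e^{2\pi\mathrm i/B}$ and $\zeta_a=\zeta+\rho\xi^a$ for $a\in[B]$. Then
\[
\frac1B\sum_ar_{\zeta_a}=\frac{r_\zeta}{1-(\rho r_\zeta)^B},
\]
which is within $2^{-B}$ of $r_\zeta$ everywhere. The Lagrange polynomials for the nodes $\zeta_a$ are
\[
\Lambda_a(s)=\frac1B\sum_{t=0}^{B-1}\Big(\frac{s-\zeta}{\rho\xi^a}\Big)^t .
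\]
Since $\Lambda_{a'}(\zeta_a)=\mathbf 1[a=a']$, there are polynomials $q_{aa'}$ of degree less than $B$ with
\[
\frac{\Lambda_{a'}(s)}{s-\zeta_a}=\frac{\mathbf 1[a=a']}{s-\zeta_a}+q_{aa'}(s).
\]
For real $|s|\le2^{2B}$ we have $|\Lambda_{a'}(s)|\le2^{3B^2}$, and so $|q_{aa'}(s)|\le2^{B^3}$. By Lemma~\ref{lem:target}, $h\,q_{aa'}(p)$ has all its box norms at most $2^{-B}$.

Take $g_a=hr_{\zeta_a}$ and $l_a=\Lambda_a(p)$. The preceding estimates give
\[
\Big\|\sum_ag_al_a\Big\|_k\ge B\big(\|hr_\zeta\|_k-2\cdot2^{-B}\big),\qquad
\|g_al_{a'}\|_{k+1}\le\mathbf 1[a=a']\,\mathcal N_{k+1}+2^{-B}.
\]
By Lemma~\ref{lem:double}, the first norm is at most $\sqrt2\,(\sqrt B\,\mathcal N_{k+1}+B2^{-B})$. Thus
\[
\mathcal N_k\le\sqrt{2/B}\;\mathcal N_{k+1}+4\cdot2^{-B},
\]
and iterating $K$ times proves the lemma.
\end{proof}

\begin{theorem}\label{thm:ptfcorr}
If $p$ is a real polynomial of degree at most $B$ with $1\le|p|\le2^B$ on the cube, then $|\E[h\,\sgn(p)]|\le2^{-K^2/3}$.
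\end{theorem}

\begin{proof}
For real $s\neq0$,
\[
\sgn(s)=\frac2\pi\int_0^\infty\frac{s\,d\tau}{s^2+\tau^2}=\frac2\pi\int_0^\infty\operatorname{Re}\frac1{s/\tau-\mathrm i}\,\frac{d\tau}\tau .
\]
If $1\le|s|\le2^B$, the ranges $\tau<2^{-B}$ and $\tau>2^{2B}$ each contribute at most $2^{-B}$. For the remaining $\tau$, Lemma~\ref{lem:res} applies to $p/\tau$. The correlation is therefore $O(B)\cdot(2^{-K(K-1)/2}+2^{-B})\le2^{-K^2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Take the largest $K$ with $KN\le n$, so that $B\ge n^{1/21}$ for large $n$. Let $H$ be $h$ on the first $KN$ variables. Apply Fact~\ref{fact:prob} to the circuit with $\eta=2^{-K^2}$. If $c$ is small enough, it produces $(B,B-2)$-PTFs. Fix the unused variables and apply Theorem~\ref{thm:ptfcorr} to each of them.
\end{proof}

\section{Reducing the number of random bits}\label{sec:reduce}

This section needs no bound on the weights.

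\begin{theorem}\label{thm:reduce}
There is a generator with seed length $\poly(D,\log n,1/\eps)$ that $\eps$-fools all degree-$D$ PTFs on $n$ variables. Each output bit is computed from the seed by a constant-depth circuit of size $2^{\poly(D,\log(n/\eps))}$.
\end{theorem}

\paragraph{The generator.}
Let $a=\lceil\log(4n+4)\rceil$ and $A=100aD$. We will choose small powers of two $\lambda$ and $\sigma$. Put $\delta=\lambda\sigma/2$ and $L=\lceil\delta^{-1}\ln(4n/\eps)\rceil$.

There are $L$ independent rounds. Each round draws a set $T\subseteq[n]$ and, independently, a string $y\in\pmo^n$. The string $y$ is $k$-wise independent, for a sufficiently large $k=\poly(D,\log(n/\delta))$. Membership of $i$ in $T$ is the AND of $\log(1/\delta)$ bits, and these $n\log(1/\delta)$ bits are also $k$-wise independent. Every coordinate $i\in T$ that has no value yet receives the value $y_i$. Coordinates left over at the end are set to $1$.

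\medskip
Fix a multilinear $p$ of degree at most $D$. After a small shift, we may assume that $p$ has no zeros on the cube.

\subsection{A random vector of derivatives}

A \emph{sample} is a finite set of tokens, each labelled by a coordinate. We write $u+i$ for $u$ together with a new token labelled $i$. We write $u\sim\Poi(\lambda)$ if each coordinate labels an independent Poisson number of tokens with mean $\lambda$. For bounded $G$ we have the elementary identities
\begin{equation}\label{eq:poisson}
\E\sum_{j\in u}G(u-j,\mathrm{label}(j))=\lambda\sum_i\E\,G(u,i),\qquad
\frac d{d\lambda}\E\,G(u)=\sum_i\E[G(u+i)-G(u)].
\end{equation}

For $I\subseteq u$, let $\partial_I$ be the product of the partial derivatives along the labels of $I$. Define
\[
P_u(x)=\big(A^{|I|/2}\partial_Ip(x)\big)_{I\subseteq u},\qquad\Phi_x(u)=|P_u(x)|^2\ge p(x)^2>0 .
\]
For disjoint samples $u$ and $v$,
\begin{equation}\label{eq:add}
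\Phi_x(u+v)=\sum_{I\subseteq v}A^{|I|}|\partial_IP_u(x)|^2 .
\end{equation}
The squared entries of $P_u(x)$, once normalized, are the law of a random set $\mathbf I\subseteq u$ with $|\mathbf I|\le D$. Put $\pi_j(u)=\Pr[j\in\mathbf I]$ and $\pi_{jj'}(u)=\Pr[j,j'\in\mathbf I]$. Then, for $v\subseteq u$,
\begin{equation}\label{eq:gibbs}
\sum_j\pi_j(u)\le D,\qquad\sum_{j\ne j'}\pi_{jj'}(u)\le D^2,\qquad
1-\frac{\Phi_x(u-v)}{\Phi_x(u)}\le\sum_{j\in v}\pi_j(u).
\end{equation}

We first show that the direction of a polynomial vector is noise stable. We then deduce that $P_u$ is usually dominated by its entry $p$.

\begin{lemma}\label{lem:noise}
Let $Q$ be a vector of real polynomials of degree at most $D$ that never vanishes on the cube, and let $F=QQ^{\top}/|Q|^2$. Let $R$ be a positive even integer. Obtain $x'$ from a uniform $x$ by flipping each coordinate independently with probability $1/R$. Then $\E|F(x)-F(x')|^2\le CD/\sqrt R$.
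\end{lemma}

\begin{proof}
As in~\cite{DRST}, place the coordinates independently into $R$ random buckets, and multiply each bucket of $x$ by a new variable. This does not increase the degree. So it suffices to prove the bound on $\pmo^R$, with $x'$ a random neighbour of $x$.

On vector-valued functions, let $\Pi$ be the projection onto degree at most $R/2$. Let $\mathsf F$ be pointwise multiplication by $F$, which is the orthogonal projection onto $\{\phi Q:\phi\text{ scalar}\}$. If $\phi$ has degree at most $R/2-D$, then $\Pi$ fixes $\phi Q$. If $\phi$ is supported on levels above $R/2+D$, then $\Pi$ annihilates $\phi Q$. So with $\gamma=2^{-R}\binom R{R/2}=\Theta(R^{-1/2})$, at most $2D\gamma2^R$ eigenvalues of $X=\mathsf F\Pi\mathsf F$ lie strictly between $0$ and $1$. Consequently
\[
|\Pi\mathsf F-\mathsf F\Pi|^2=2\operatorname{tr}(X-X^2)\le D\gamma2^R .
\]
For neighbours $x,x'$ the kernel of $\Pi$ equals $2^{-R}\binom{R-1}{R/2}=\gamma/2$. The corresponding block of the commutator is therefore $\frac\gamma2(F(x')-F(x))$. Summing over the $R2^R$ ordered pairs of neighbours gives $\E|F(x)-F(x')|^2\le4D/(R\gamma)$.
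\end{proof}

\begin{lemma}\label{lem:anti}
For $0<\lambda\le1$, uniform $x$ and $u\sim\Poi(\lambda)$, we have $\E[1-p(x)^2/\Phi_x(u)]\le CAD^4\lambda^{1/3}$.
\end{lemma}

\begin{proof}
Write $P=P_u(x)$, $F=PP^\top/|P|^2$ and $\Delta_iF=F(x)-F(x^i)$. Put
\[
s_i=\pi_i(u+i)=\frac{A|\partial_iP|^2}{|P|^2+A|\partial_iP|^2},\qquad
s_{ij}=\pi_{ij}(u+i+j)=\frac{A^2|\partial_i\partial_jP|^2}{\Phi_x(u+i+j)} .
\]
Since $P_u(x^i)=P-2x_i\partial_iP$, we have
\begin{equation}\label{eq:flip}
|P_u(x^i)|^2\le2\Phi_x(u+i).
\end{equation}
In particular, flipping $x_i$ changes $s_i$ by a factor of at most $3$. The map $v\mapsto vv^\top/|v|^2$ has values of norm $1$, first derivatives $O(|v|^{-1})$ and second derivatives $O(|v|^{-2})$. Hence $|\Delta_iF|^2\le Cs_i$.

\emph{Second differences.} For $i\neq j$ we claim that $|\Delta_i\Delta_jF|^2$ is at most $C$ times the sum of $s_is_j+s_{ij}$ over the four corners of the square at $x$ in directions $i,j$.

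Let $S_i$ and $S_j$ be the maxima of $s_i$ and $s_j$ over the corners. Every $i$-edge of the square meets every $j$-edge, so $s_is_j\ge S_iS_j/9$ at some corner. If $S_i$ exceeds a small absolute constant, the claim follows from $|\Delta_i\Delta_jF|^2\le CS_j$. The same applies with $i$ and $j$ exchanged. Otherwise the four values of $P_u$ are within $|P|/10$ of each other. Then $\Phi_x(u+i+j)\le CA^2|P|^2$, and Taylor's theorem gives
\[
|\Delta_i\Delta_jF|\le C\frac{|\partial_iP||\partial_jP|}{|P|^2}+C\frac{|\partial_i\partial_jP|}{|P|}\le C\big(\sqrt{s_is_j}+\sqrt{s_{ij}}\big).
\]
This proves the claim.

Applying the first identity of~\eqref{eq:poisson} twice, and then~\eqref{eq:gibbs}, gives $\lambda^2\sum_{i,j}\E s_{ij}\le D^2$. If $|\partial_iP|\le|\partial_jP|$, then $s_j\le2\pi_j(u+i+j)$ by~\eqref{eq:add}. By symmetry and the same identity,
\[
\lambda^2\sum_{i,j}\E s_is_j\le4\,\E\sum_{j\in u}\pi_j(u)\sum_{j'\in u-j}\pi_{j'}(u-j)\le4D^2 .
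\]
Hence $\sum_{i\ne j}\E|\Delta_i\Delta_jF|^2\le CD^2/\lambda^2$.

\emph{First differences.} For integers $s\ge0$ and $R\ge2$, Bonferroni's inequality gives
\[
s\le\tfrac R2\big(1-(1-2/R)^s\big)+s(s-1)/R .
\]
Apply this with $s=|S|$ to each Fourier coefficient of $F$. Lemma~\ref{lem:noise} and the bound on second differences, with an even $R=\Theta(\lambda^{-4/3})$, give
\begin{equation}\label{eq:energy}
\sum_i\E|\Delta_iF|^2\le C\Big(D\sqrt R+\frac{D^2}{\lambda^2R}\Big)\le CD^2\lambda^{-2/3}.
\end{equation}

\emph{A differential inequality.} For a nonzero vector $v$ indexed like $P$ and supported on sets of size at most $D$, let $m(v)=\sum_I|I|v_I^2/|v|^2$. Let $\mu(\lambda)=\E\,m(P)$. By~\eqref{eq:poisson}, $\mu(\lambda)=\lambda\sum_i\E s_i$.

Let $\vartheta_i$ be the angle between $P$ and $\partial_iP$; terms with $\partial_iP=0$ contribute nothing below. The difference of the projections onto these two vectors has eigenvalues $\pm\sin\vartheta_i$ and $0$. Hence $|m(\partial_iP)-m(P)|\le D\sin\vartheta_i$, and
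\[
m(P_{u+i})-m(P)=s_i\big(1+m(\partial_iP)-m(P)\big)\ge\frac{s_i}2-\frac{D^2}2s_i\sin^2\vartheta_i .
\]
By~\eqref{eq:flip},
\[
|\Delta_iF|^2=\frac{8|\partial_iP|^2\sin^2\vartheta_i}{|P_u(x^i)|^2}\ge\frac4As_i\sin^2\vartheta_i .
\]
Now \eqref{eq:poisson} and~\eqref{eq:energy} yield $\lambda\mu'(\lambda)\ge\mu(\lambda)/2-CAD^4\lambda^{1/3}$. Equivalently, $(\lambda^{-1/2}\mu)'\ge-CAD^4\lambda^{-7/6}$. Integrating over $[\lambda,1]$ and using $\mu(1)\le D$ gives $\mu(\lambda)\le CAD^4\lambda^{1/3}$.

Finally, $p^2/\Phi_x(u+i)=(1-s_i)\,p^2/\Phi_x(u)$. So the quantity in the lemma has derivative at most $\mu(\lambda)/\lambda$, and it vanishes at $\lambda=0$. Integrating once more completes the proof.
\end{proof}

\subsection{One round of the generator}

Fix a smooth $\psi:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[\frac12,\infty)$. Put $\varphi(v)=\psi(v_\emptyset/|v|)$. The derivatives of $\varphi$ of order $s\le20$ are at most $C|v|^{-s}$, independently of the dimension.

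\begin{lemma}\label{lem:round}
Fix the values of some coordinates, and let $x$ be uniform on the others. Let $x'$ be $x$ with the unfixed coordinates in $T$ overwritten by $y$, where $(T,y)$ is one round of the generator. For an independent $u\sim\Poi(\lambda)$,
\[
|\E\,\varphi(P_u(x))-\E\,\varphi(P_u(x'))|\le CD^2\log^2(n/\sigma)\,\sigma^{5/4}.
\]
\end{lemma}

\begin{proof}
Remove the fixed coordinates from $T$, and view $T$ as a sample with one token per element. For a sample $v$, put $\theta_x(v)=\Phi_x(u+v)/\Phi_x(u)-1$. Call $v$ \emph{$\tau$-rough at $x$} if $\theta_x(v)>\tau$ and, for every token $j\in v$ with label $i$,
\[
\max\{\theta_x(v-j),\theta_{x^i}(v-j)\}>\tau .
\]
Since $\theta$ is monotone, any sample containing a rough sample is rough.

\emph{Truly random sets are rarely rough.} Fix $x$ and $\tau\le1$. If the bits defining $T$ are fully independent, then $T$ can be coupled to lie inside $v\sim\Poi(2\delta)$. Condition on $z=u+v$. Each token of $z$ then belongs to $v$ independently, with probability at most $\sigma$. By~\eqref{eq:gibbs}, $\theta_x(v)>\tau$ implies $\sum_{j\in v}\pi_j(z)>\tau/2$.

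Call $j$ heavy if $\pi_j(z)\ge\sqrt\sigma$. The part of this sum that comes from the other tokens has second moment at most $D\sigma^{3/2}+D^2\sigma^2$. So it exceeds $\tau/2$ with probability at most $8D^2\sigma^{3/2}/\tau^2$.

There are at most $D/\sqrt\sigma$ heavy tokens. Suppose that one of them, $j$, with label $i$, lies in $v$. Apply~\eqref{eq:gibbs} to $z-j$, at $x$ and at $x^i$. By Markov's inequality, each of $\theta_x(v-j)$ and $\theta_{x^i}(v-j)$ exceeds $\tau$ with conditional probability at most $2\sigma D/\tau$. Altogether, $T$ is $\tau$-rough at $x$ with probability at most $12D^2\sigma^{3/2}/\tau^2$.

\emph{The same holds for pseudorandom sets.} Fix $x$ and $u$, and let $t=\lceil10\log(n/\sigma)\rceil$. By~\eqref{eq:add}, each of $\theta_x(T)$, $\theta_x(T-i)$ and $\theta_{x^i}(T-i)$ has the form
\[
\theta=\sum_{1\le|I|\le D}c_I\mathbf 1[I\subseteq T],\qquad c_I\ge0 .
\]
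Form a random DNF by keeping the term $[I\subseteq T]$ with probability $1-e^{-c_I/(2\tau)}$, and take the AND of $t$ independent copies. This test accepts with probability $(1-e^{-\theta/(2\tau)})^t$. That is at most $2^{-t}$ if $\theta\le\tau$, and at least $1-te^{-t}$ if $\theta>2t\tau$.

Combine these tests as in the definition of roughness. The result is a random constant-depth circuit, in the bits defining $T$, of size $\poly(t,(n+1)^D,\log(1/\delta))$. Except with probability $\sigma^2$, it accepts any given $T$ that is $2t\tau$-rough and rejects any given $T$ that is not $\tau$-rough. Choose $\tau$ so that $\tau':=2t\tau=\sigma^{1/8}$. Apply Fact~\ref{fact:bra} with error $\sigma^2$ and average over $u$. For the set $T$ of the generator and every $x$, we get
\begin{equation}\label{eq:rough}
\Pr_{u,T}[T\text{ is $\tau'$-rough at }x]\le Ct^2D^2\sigma^{5/4}.
\end{equation}

\emph{From vertices to subcubes.} Fix $u$. Let $Q$ be the restriction of $P_u$ to a subcube with free coordinates $T'$, and put $Y=\sum_{I\ne\emptyset}A^{|I|}|\widehat Q(I)|^2$. Call the subcube \emph{flat} if $Y\le4\tau'|\widehat Q(\emptyset)|^2$. We claim that if it is not flat, then $\theta_x(T')>\tau'$ for all but a $2^{1-a}$ fraction of its points.

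Let $Z=(A^{|I|/2}\partial_IQ)_{\emptyset\ne I\subseteq T'}$. Then $\theta_x(T')=|Z(x)|^2/|Q(x)|^2$ and $|\E Z|^2=Y$. Since $A=100aD$,
\[
\sum_{I\ne\emptyset}a^{|I|}|\widehat Z(I)|^2\le\sum_{I\ne\emptyset}\big((A+a)^{|I|}-A^{|I|}\big)|\widehat Q(I)|^2\le(e^{0.01}-1)Y,
\qquad\sum_{I\ne\emptyset}a^{|I|}|\widehat Q(I)|^2\le\frac Y{100}.
\]
By Fact~\ref{fact:hyp} and Markov's inequality, both $Z$ and $Q$ are within $0.21\sqrt Y$ of their means, except with probability $2^{1-a}$. In that event $|Z(x)|\ge0.79\sqrt Y$ and $|Q(x)|\le0.71\sqrt{Y/\tau'}$. This proves the claim.

Call the subcube through $x$ with free coordinates $T$ \emph{tame} if it is flat, or if fixing some single coordinate splits it into two flat halves. Suppose it is not tame. Apply the claim to the subcube itself and to one non-flat half for each $i\in T$. As $(n+1)2^{1-a}\le1/2$, the set $T$ is $\tau'$-rough at half or more of the points of the subcube. By~\eqref{eq:rough}, the subcube is therefore tame except with probability $Ct^2D^2\sigma^{5/4}$.

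\emph{Flat subcubes are fooled.} On a flat subcube put $v_0=\widehat Q(\emptyset)$, which is nonzero because $Q$ is. Let $\mathcal T$ be the degree-$19$ Taylor polynomial of $\varphi$ at $v_0$. For every $v\ne0$,
\[
|\varphi(v)-\mathcal T(v)|\le C|v-v_0|^{20}/|v_0|^{20}.
\]
This is Taylor's theorem when $|v-v_0|\le|v_0|/2$, and follows by bounding each term otherwise. Both $\mathcal T(Q)$ and $|Q-v_0|^{20}$ have degree at most $20D$, so their means are the same for $20D$-wise independent and for uniform inputs. By Fact~\ref{fact:hyp} and flatness, the remainder has mean at most $C(4\tau')^{10}=O(\sigma^{5/4})$.

On a tame subcube we apply this bound directly, or after conditioning on one coordinate of $y$. On any other subcube the error is at most $1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
We have $\varphi(P_u(x))\le\mathbf 1[p(x)>0]$, with equality unless $p(x)^2<\Phi_x(u)/4$. By Lemma~\ref{lem:anti}, we can choose $\lambda=1/\poly(D,\log n,1/\eps)$ so that this exception has probability at most $\eps/4$ for uniform $x$.

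Perform the rounds one at a time, filling the unassigned coordinates uniformly. By Lemma~\ref{lem:round}, the total change in $\E\,\varphi(P_u)$ is
\[
O\big(LD^2\log^2(n/\sigma)\,\sigma^{5/4}\big)=O\big(\lambda^{-1}\log(n/\eps)\,D^2\log^2(n/\sigma)\,\sigma^{1/4}\big).
\]
This is at most $\eps/4$ for a suitable $\sigma=1/\poly(D,\log n,1/\eps)$. Some coordinate remains unassigned with probability at most $n(1-\delta)^L\le\eps/4$. So the generator makes $p$ positive with probability at least $\Pr_x[p(x)>0]-\eps$. Applying the same argument to $-p$ gives the other inequality.

Each round uses $\kappa=\poly(D,\log(n/\eps))$ seed bits, so the seed length is $L\kappa$. An output bit is the value supplied by the first round that selects it. This is a decision list of length $L$ over functions of $\kappa$ bits, which has constant-depth circuits of size $\poly(L)2^\kappa$.
\end{proof}

\appendix

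\section{From the correlation bound to the generators}\label{sec:NW}

\begin{theorem}\label{thm:ptfprg}
The $(D,w)$-PTFs on $n$ variables can be $\eps$-fooled with seed length
\[
\poly(D,w,\log n)+2^{O(\sqrt{\log(1/\eps)})}.
\]
\end{theorem}

\begin{proof}
Let $G$ be the generator of Theorem~\ref{thm:reduce} with error $\eps/4$, and let $M=\poly(D,\log n,1/\eps)$ be its seed length. Apply Fact~\ref{fact:prob} with $\eta=\eps/8$ to the composition of the given PTF with $G$. It now suffices to fool $(D',w')$-PTFs on $M$ bits with error $\eps/2$, where $D',w'\le\poly(D,w,\log(n/\eps))$.

Choose the least sufficiently large $K$ with
\[
2^K\ge\max\{D'\log M,\;w'+2\}\qquad\text{and}\qquad M2^{-K^2/3}\le\eps/2 .
\]
Let $r\le2^{20K}$ be the input length of $h$. Take sets $T_1,\dots,T_M$ of size $r$ in a universe of size $O(r^2)$, with pairwise intersections at most $\log M$. Graphs of polynomials of degree at most $\log M$ over a field of size between $r$ and $2r$ provide such a design~\cite{NW}. The $i$th output bit is $h$ applied to the seed bits in $T_i$.

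Consider a test $\sgn(p)$ with $\deg p\le D'$ and $1\le|p|\le2^{w'+2}$. In the $i$th hybrid, the first $i$ bits are generated and the rest are uniform. The means of the test under hybrids $i$ and $i-1$ differ by
\[
\tfrac12\E\big[h\cdot(\sgn(p_+)-\sgn(p_-))\big],
\]
where $p_\pm$ is $p$ evaluated on the hybrid with bit $i$ set to $\pm1$. Fix the later bits and the seed bits outside $T_i$. Each earlier bit then depends on at most $\log M$ variables. So $p_\pm$ has degree at most $D'\log M$, and all its values are values of $p$. By Theorem~\ref{thm:ptfcorr}, each step contributes at most $2^{-K^2/3}$, and the total is at most $\eps/2$.

The seed length is $2^{O(K)}=\poly(D,w,\log n)\cdot2^{O(\sqrt{\log(1/\eps)})}$. The stated form follows from $xy\le x^2+y^2$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Apply Fact~\ref{fact:prob} to the circuit with $\eta=\eps/4$. In case (a) it produces $(D,w)$-PTFs with $D,w\le(\log(SW/\eps))^{O(d)}$, and we use Theorem~\ref{thm:ptfprg} with error $\eps/2$. In case (b), write the top gate with integer weights of any size. The PTFs have degree $(\log(S/\eps))^{O(d)}$, and we use Theorem~\ref{thm:reduce} with error $\eps/2$. In both cases the powers of $\log(1/\eps)$ are absorbed by the other term in $\eps$, since $d$ is constant.\qed

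\paragraph{Proof of Corollary~\ref{cor:many}.}
Beigel~\cite{Bei} proved that a constant-depth circuit of size $2^m$ with $m$ majority gates is equivalent to a constant-depth circuit of size $2^{m^{O(1)}}$ whose only majority gate is at the top. Take $m=\max\{s,\lceil\log S\rceil\}$ and apply Theorem~\ref{thm:main}(a).\qed

\end{document}
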